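\documentclass[12pt,reqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\setlist[enumerate]{label=(\alph*)}

\title{Taut foliations from actions on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed, oriented, irreducible, non-Haken 3-manifold with left-orderable fundamental group admits a cooriented taut foliation, and hence is not an L-space. This establishes two implications of the L-space conjecture for all non-Haken manifolds. The same conclusion holds for Haken manifolds whose fundamental group acts nontrivially on the line by $C^1$ diffeomorphisms. In particular, every nontrivial representation into $\widetilde{\mathrm{PSL}}_2(\R)$ gives rise to a taut foliation, and so does every pseudo-Anosov flow on a non-Haken hyperbolic homology sphere. The proof replaces minimization of the Thurston norm with a continuity argument.
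\end{abstract}

\section{Introduction}

The basic existence theorem for taut foliations is due to Gabai. It can be phrased as follows.

\begin{thm}[\cite{Gabai}]\label{thm:gabai}
Let $M$ be a closed, oriented, irreducible 3-manifold. If $\pi_1(M)$ acts nontrivially on $\R$ by translations, then $M$ admits a cooriented taut foliation.
\end{thm}

We extend this theorem to actions which preserve no measure. All actions in this paper preserve orientation, foliations are $C^0$, and the trivial group is not considered left-orderable.

\begin{mainthm}\label{thm:A}
Let $M$ be a closed, oriented, irreducible 3-manifold which is not Haken. If $\pi_1(M)$ is left-orderable, then $M$ admits a cooriented taut foliation.
\end{mainthm}

A countable left-orderable group acts on $\R$ without a global fixed point. So Theorem~\ref{thm:A} is a special case of the next result.

\begin{mainthm}\label{thm:B}
Let $M$ be a closed, oriented, irreducible 3-manifold, and let $\rho$ be an action of $\pi_1(M)$ on $\R$ without a global fixed point. Suppose that either
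\begin{enumerate}
\item no fundamental group of a closed, two-sided, embedded incompressible surface in $M$ fixes a point of $\R$, or
\item $\rho$ is an action by $C^1$ diffeomorphisms.
\end{enumerate}
Then $M$ admits a cooriented taut foliation.
\end{mainthm}

\begin{rmk}
We do not settle the case of a general continuous action on a Haken manifold. Hypotheses (a) and (b) are used only in Proposition~\ref{prop:jump}.
\end{rmk}

Gabai starts from a surface of least complexity in a homology class. An action on $\R$ still determines a lamination, by way of the level sets of an equivariant function on the universal cover. But with no invariant measure, the complexity of the level sets cannot be summed, and there is nothing to minimize. What survives is the condition for being a minimizer, namely that each complementary region is a taut sutured manifold. We produce a lamination satisfying this condition by continuation.

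Put weights on the edges of a one-vertex triangulation, and measure a surface by its weight minus $t$ times its Euler characteristic. For $t=0$ the obvious lamination satisfies the minimizing condition. We then increase $t$ to $\infty$. Two observations make this possible.
\begin{enumerate}[label=\arabic*.]
\item If the weights are rationally independent, a parity argument shows that the complement of the lamination has at most two non-product pieces. When the minimizing condition is about to fail, we restore it by sliding one piece along $\R$ while the other stays put.
\item The sliding piece gets stuck when its fundamental group has a fixed point, and must then be decomposed. Under hypothesis (a), its action factors through a free group. It can therefore be deformed to an action by translations, where minimization is available.
\end{enumerate}

Our measure of complexity is a variant of Scharlemann's generalized Thurston norm \cite{Scharlemann}. The initial lamination comes from orienting the edges of a triangulation, as in the work of Calegari \cite{Calegari} and Dunfield \cite{Dunfield}.

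\subsection{The L-space conjecture}

Theorem~\ref{thm:A} is part of the following conjecture.

\begin{conj}[\cite{BGW,Juhasz}]
For an irreducible rational homology 3-sphere $M$, the following are equivalent: $\pi_1(M)$ is left-orderable; $M$ admits a cooriented taut foliation; $M$ is not an L-space.
\end{conj}

Left-orderability was known to imply the existence of a taut foliation for Seifert fibered spaces \cite{BRW} and for graph manifolds \cite{BC}. The closest earlier result is the theorem of Tao Li, who proved this implication for manifolds of Heegaard genus two \cite{Li}.

A rational homology sphere with a cooriented taut foliation is not an L-space, and it carries tight contact structures of both signs \cite{OS,Bowden,KR}. Any nontrivial action restricts to an action without a global fixed point on some open interval. Therefore:

\begin{cor}
Let $M$ be an irreducible rational homology 3-sphere. Suppose that $M$ is non-Haken with left-orderable fundamental group, or that $\pi_1(M)$ has a nontrivial representation into $\widetilde{\mathrm{PSL}}_2(\R)$. Then $M$ admits a cooriented taut foliation, carries tight contact structures of both signs, and is not an L-space.
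\end{cor}

Representations into $\widetilde{\mathrm{PSL}}_2(\R)$ are one of the main tools for ordering Dehn fillings; see \cite{CullerDunfield}. Every irreducible manifold ordered in this way therefore has a taut foliation.

\subsection{Pseudo-Anosov flows}

Zung \cite{Zung} relates pseudo-Anosov flows to tight contact structures in order to prove a finiteness theorem. He singles out the flows whose closed orbits all act by increasing homeomorphisms of a line, and asks how the contact structures coming from taut foliations fit into the picture. Finiteness on hyperbolic manifolds has since been proved by Gabai and Li \cite{GabaiLi}, which leaves the question of which of these structures force the others to exist. Theorem~\ref{thm:A} passes from flows to foliations and contact structures, with no assumption on the signs of a Birkhoff section or on the orientability of the invariant foliations.

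\begin{cor}\label{cor:pA}
A non-Haken hyperbolic integer homology sphere with a pseudo-Anosov flow admits a cooriented taut foliation, and hence tight contact structures of both signs.
\end{cor}

Indeed, the fundamental group acts faithfully on a circle by \cite{CD}, and this action lifts to $\R$ because $H^2(M;\Z)=0$.

\section{Preliminaries}

Fix $M$ and $\rho$ as in Theorem~\ref{thm:B}. \emph{We assume throughout, for a contradiction, that $M$ has no cooriented taut foliation.} By Theorem~\ref{thm:gabai}, $b_1(M)=0$, so every closed oriented surface in $M$ separates. Recall that a foliation without closed leaves is taut.

Since $\pi_1(M)$ is infinite, $M$ has a one-vertex triangulation in which the only normal sphere is the vertex link \cite{JR}. Fix one, and let $L$ be its 1-skeleton. Assign to the edges $e$ positive weights $w_e$ which are linearly independent over $\Q$.

\subsection{Energy}

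Surfaces are cooriented, embedded, and transverse to $L$. Given $t\geq 0$, the \emph{weight} and \emph{energy} of a compact surface $F$ are
\[
w(F)=\sum_e w_e\,|F\cap e|,\qquad E(F)=w(F)-t\chi(F).
\]
The parameter $t$ is fixed unless we say otherwise. A disk is \emph{light} if its weight is less than $t$. A closed connected surface of negative energy is a sphere, which we call a \emph{negative sphere}. If a negative sphere is divided by a nonempty finite family of disjoint circles, then one of the innermost disks is light.

A \emph{minimizer} is a surface of least energy among the surfaces without sphere components that have a given boundary and a given homology class rel boundary. We always delete closed components of weight zero from a minimizer. No component of a minimizer is a closed surface in a ball.

The boundary of a sutured manifold $G\subset M$ consists of a bottom $R_-$, a top $R_+$, and annuli. The annuli are fibered by vertical intervals and are disjoint from $L$. A \emph{product} is a sutured manifold $\Sigma\times I$ which meets $L$ in vertical intervals. A \emph{trivial ball} is a ball with one suture, with no condition on $L$. We put
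\[
k(G)=\chi(R_-)-\chi(R_+),
\]
and call $G$ \emph{balanced} if $E(R_-)=E(R_+)$.

A \emph{competitor} in $G$ is a surface $R$ without sphere components, bounded by one core of each annulus, which divides $G$ into a lower part containing $R_-$ and an upper part containing $R_+$. We write $k(R)=\chi(R_-)-\chi(R)$. We say that $G$ is \emph{$E$-taut} if it is irreducible, $R_\pm$ have no sphere components, and
\[
E(R)\geq E(R_-)\quad\text{and}\quad E(R)\geq E(R_+)
\]
for every competitor $R$. In that case $G$ is balanced. The definition also applies when $G$ is a product outside a compact set: we use competitors which are parallel to $R_\pm$ outside a compact set, so that differences of energies make sense. Products without sphere boundary are $E$-taut. Cutting an $E$-taut manifold along a minimizing competitor gives $E$-taut manifolds. The surfaces $R_\pm$ will never have closed components of weight zero.

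An \emph{exchange} on a minimizer $F$ replaces a disk $D'\subset F$ with a disk $D$ of the same weight, where $D\cap F=\partial D=\partial D'$. In an irreducible manifold, this is an isotopy across a ball whose interior misses $F$.

\begin{lem}\label{lem:surgery}
Let $G$ be irreducible.
\begin{enumerate}
\item Let $F$ be a minimizer in $G$, or let $F=R_\pm$ with $G$ $E$-taut. If $D$ is a light disk with $D\cap F=\partial D$, then $\partial D$ bounds a disk $D'\subset F$ with $w(D')\leq w(D)$.
\item Two transverse minimizers, possibly in different classes, can be modified by exchanges so that no circle of intersection bounds a light disk in either of them.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Surger $F$ along $D$ and discard spheres. If $\partial D$ were essential, the energy would drop, either by $2t-2w(D)$ or by the weight of a torus component. So $\partial D$ bounds a disk $D'$, and the energy changes by $w(D)-w(D')\geq0$.

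(b) Among the disks in either surface bounded by circles of intersection, take an innermost one $D$ of least weight. If $D$ is light, then (a) gives a disk $D'$ in the other surface, and $w(D')=w(D)$ by our choice. Exchanging $D'$ for a parallel copy of $D$ reduces the number of circles.
\end{proof}

Suppose $A\subset G$ is a compact submanifold whose frontier $F$ is properly embedded and meets the annuli in vertical intervals. Put $R(A)=(R_-\setminus A)\cup F\cup(A\cap R_+)$. After a small isotopy this is a competitor, except that it may have sphere components. We have
\begin{align*}
\Delta_G(A)&:=E(R(A))-E(R_-)\\
&\phantom{:}=w(F)+w(A\cap R_+)-w(A\cap R_-)-2t\,\chi(A,A\cap R_-).
\end{align*}
If $G$ is $E$-taut, then $\Delta_G(A)\geq 0$ unless $R(A)$ contains a negative sphere.

Now let $N$ be a fibered neighbourhood of a cooriented branched surface in $G$ which contains $R_\pm$. Suppose that $L\cap N$ and $A\cap N$ are unions of fibers. If $G_i$ are the sutured manifolds complementary to $N$, then
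\begin{equation}\label{eq:sum}
\Delta_G(A)=\sum_i\Delta_{G_i}(A\cap G_i).
\end{equation}
This holds because the weights at the two ends of a fiber cancel, and a half-open fiber contributes nothing to the relative Euler characteristic. Taking $A=G$ shows that $k$ and $E(R_+)-E(R_-)$ are additive.

\subsection{Laminations}

A \emph{cell} is a piece of a tetrahedron cut out by disjoint cooriented normal disks. A \emph{chamber} is either $M$, or a compact, connected, irreducible sutured manifold assembled from cells along pieces of faces. In the second case $R_\pm$ are unions of normal disks, and the annuli are unions of rectangles in faces, pushed slightly inward to miss $L$.

\begin{rmk}\label{rmk:normal}
Let $t>0$, and let $\delta$ be the minimum of $2t$ and the $w_e$. Haken's normalization procedure applies to surfaces in a chamber which cross the vertical intervals of the annuli positively. It uses isotopies that reduce weight, surgeries on disks of weight zero, and deletions of closed components. We discard spheres as they appear. Each step either lowers the energy by at least $\delta$, or preserves the weight, the Euler characteristic, and the side on which the vertex lies. In particular, disjoint minimizing competitors can be made normal without changing these data.
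\end{rmk}

A \emph{lamination} $\Lambda$ in a chamber $X$ will be cooriented, nowhere dense, a union of normal disks, and without sphere leaves. It must contain $R_\pm(X)$ and cross the vertical intervals of the annuli positively. A \emph{stack} is a maximal family of consecutive parallel disks of $\Lambda$ with the same coorientation in a cell of $X$. We require that there be finitely many stacks. Their combinatorial arrangement is the \emph{pattern} $P$ of $\Lambda$. Collapsing the stacks gives a cooriented branched surface $B(P)$, as in \cite{FO}.

The \emph{regions} of $\Lambda$ are the completions of the components of $X\setminus\Lambda$. We call $\Lambda$ \emph{$E$-taut} if all its regions are. Regions are unions of cells of three kinds. A cell between two parallel disks is a \emph{product cell} if their coorientations agree, and a \emph{folded cell} if they disagree. The remaining cells are \emph{special}, and there are at most six of them in a tetrahedron. Likewise, $\Lambda$ cuts each face into pieces. We call a piece a \emph{window} unless it is a rectangle between parallel arcs with the same coorientation.

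Gluing the special and folded cells along windows produces finitely many compact sutured manifolds, the \emph{blocks}. They are the complementary pieces of $B(P)$. Shrink them slightly away from their annuli. What is left of the regions is then a product. A component $D^2\times I$ of this product which is attached to a block is a \emph{product disk}. A \emph{gut} is a block together with all of its light product disks.

\subsection{Levels}

Let $\alpha$ be an action of $\pi_1(X)$ on $\R$. A system of \emph{levels} for a pattern $P$ is an $\alpha$-equivariant real function $y$ on the set of lifts of blocks to the universal cover of $X$, which increases strictly across every stack that has blocks on both sides.

\begin{constr}
Given levels $y$, choose a countable dense invariant subset of $\R$ containing the values of $y$, and replace each of its points $a$ with two points $a^-<a^+$. Index the disks of a lifted stack between levels $a<b$ by the interval $[a^+,b^-]$. For stacks containing a disk of $R_-(X)$ or $R_+(X)$, use $a=-\infty$ or $b=+\infty$. Across each face, glue disks with the same index. The result is a lamination $\Lambda(P,y)$ with pattern $P$.
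\end{constr}

A \emph{state} for $\alpha$ is an $E$-taut lamination of the form $\Lambda(P,y)$.

\begin{lem}\label{lem:closed}
Suppose that the blocks of $P$ are balanced. Then $B(P)$ carries no closed connected surface which bounds in $X$. Any lamination with levels which is carried by $B(P)$ has irreducible regions.
\end{lem}

\begin{proof}
By additivity, such a surface has energy zero. It is therefore a normal sphere, so it is the vertex link. Then every corner of every tetrahedron is cut off by a triangle of $P$. In a lamination with pattern $P$ the innermost triangles would form a sphere leaf, which we have excluded.

A sphere in a region bounds a ball in $X$. This ball lifts to the universal cover, where a leaf meets each stack at most once. So a leaf inside the ball would be closed, and there is no such leaf.
\end{proof}

\subsection{Parity}

Each face has a central window, which meets all three sides. The \emph{marks} are the vertex and the centers of the faces. A block contains the center of a face if it contains the central window.

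\begin{lem}\label{lem:parity}
For each $t$ there is a partition of the marks into two sets, one possibly empty, with the following property. The marks in any balanced union of blocks form a union of these sets. If $k=0$ for this union of blocks, then it contains all of the marks or none. Every balanced block contains a mark.
\end{lem}

\begin{proof}
Let $G$ be a union of blocks. For a corner $c$ of a face, count the normal arcs around $c$ which bound windows of $G$, with sign $+$ for arcs in $R_+$ and $-$ for arcs in $R_-$. Call the result $m_c$. Walking from the corner to the center, we see that $m_c$ is odd exactly when $G$ contains just one of the vertex and the center of that face.

Let $n_e=|R_+\cap e|-|R_-\cap e|$. Then $n_e=m_c+m_{c'}$ whenever $e$ is the side of a face joining the corners $c$ and $c'$. These equations show that $n$ determines $m$. If $G$ is balanced, then
\[
tk+\sum_e w_en_e=0 .
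\]
Consider the group of all integer vectors $(k,m,n)$ satisfying these equations. If $k=0$, then $n=0$ by independence of the weights, and so $m=0$. Thus the group is cyclic, and $m\bmod 2$ takes at most one nonzero value. This proves the first two claims.

A block without marks consists of folded cells. It is an $I$-bundle over a closed surface, and its boundary is all top or all bottom. If it were balanced, it would have a sphere leaf in its boundary.
\end{proof}

So a lamination with balanced blocks has at most two blocks. If $X=M$ and there are two, they have opposite nonzero values of $k$, and $t>0$.

\begin{rmk}\label{rmk:ball}
A balanced trivial ball made of blocks and product cells has $k=0$, so if it contains a mark then it contains all of them. This is impossible in a chamber which misses the vertex. If $X=M$, and a lamination without closed leaves has all its blocks in such a ball, then all its regions are $I$-bundles and it extends to a taut foliation. This contradicts our standing assumption. In particular, in either kind of chamber, no gut of a lamination with balanced blocks is a trivial ball.
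\end{rmk}

\section{Constructions}

\subsection{Recognizing tautness}

\begin{lem}\label{lem:guts}
\leavevmode
\begin{enumerate}
\item If an $E$-taut manifold $Q$ is cut along vertical annuli in a product part, then the compact pieces are $E$-taut.
\item Suppose that the regions of $\Lambda$ are irreducible, and that its guts are $E$-taut and are not trivial balls. Then $\Lambda$ is $E$-taut. Moreover, no core of an annulus of a gut bounds a light disk, either in the gut or in the product part outside the guts.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The pieces are irreducible. Extend a competitor in a piece by a parallel copy of the rest of $R_-(Q)$ or of $R_+(Q)$. This creates no sphere, since such a sphere would meet a vertical interval exactly once and $Q$ is irreducible. The inequalities follow.

(b) If a core bounded a light disk in the gut, then by Lemma~\ref{lem:surgery}(a) the adjacent components of $R_\pm$ would be disks, and the gut would be a trivial ball. If it bounded a light disk in the product part, that component would be a light product disk, and these have already been attached.

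Now let $R$ be a competitor in a region. Remove the inessential circles in which $R$ meets the annuli of the guts, by surgery and by discarding spheres. This does not raise the energy. Each annulus now meets $R$ in an odd number of cores with alternating coorientations. Cut along the annuli, and on each side join all but one of these circles in adjacent pairs by annuli of weight zero. The total energy is unchanged. By the first paragraph, no negative sphere appears. So the inequalities for the guts and for the product part add up to the inequalities for $R$.
\end{proof}

A surface $F$ is in \emph{general position} if it is transverse to $\Lambda$ and $F\cap L$ misses $\Lambda$. This can be arranged without changing the weight, by making $F$ vertical in a fibered neighbourhood of $B(P)$. The next two arguments are weighted versions of those of Novikov \cite{Novikov} and of Roussarie and Thurston \cite{Roussarie,ThurstonNorm}.

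\begin{lem}\label{lem:disk}
Let $\Lambda$ be $E$-taut, and let $D'$ be a light disk in general position whose boundary lies in a leaf. Then $\partial D'$ bounds a disk of weight at most $w(D')$ in that leaf.
\end{lem}

\begin{proof}
The closed curves of $D'\cap\Lambda$ form a compact set. Call such a curve \emph{good} if it bounds a disk in its leaf which weighs no more than the disk it bounds in $D'$. By Reeb stability and general position, goodness is an open condition. So if some curve is bad, there is an innermost bad curve $\ell$.

Suppose that $\ell$ is a limit of closed curves inside it. Their leaf disks have bounded weight and bounded boundary length, so they meet boundedly many normal disks. A subsequence converges to a null-homotopy of $\ell$ in its leaf, which shows that $\ell$ is good.

Otherwise, let $\ell_1,\dots,\ell_r$ be the outermost closed curves strictly inside $\ell$, where $r\geq0$. They are good, so nothing spirals onto them. By Poincar\'e--Bendixson, the planar surface between $\ell$ and the $\ell_i$ lies in a single region. If the leaf disk of some $\ell_i$ contains $\ell$, then $\ell$ is good. If not, cap off the planar surface with these leaf disks, pushed into the region, with inner disks pushed further. We get an embedded light disk bounded by $\ell$, which weighs no more than the original one. By Lemma~\ref{lem:surgery}(a), $\ell$ is again good. So there is no bad curve.
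\end{proof}

\begin{prop}\label{prop:merge}
Let $C\neq M$ be a chamber which is not a trivial ball. If $C$ contains an $E$-taut lamination $\Lambda$, then $C$ is $E$-taut.
\end{prop}

\begin{proof}
By additivity, $C$ is balanced. Let $F$ be a minimizing competitor. Slide its boundary onto $R_-$, just inside the annuli, and put it in general position. We must show that $E(F)\geq E(R_-)$.

Call a closed curve of $F\cap\Lambda$ \emph{light} if it bounds a light disk in $F$. By Lemma~\ref{lem:disk}, it then bounds a disk of no greater weight in its leaf. Conversely, suppose a curve $\ell$ bounds a light disk $D$ in its leaf. An innermost circle of $D\cap F$ bounds a disk in $F$ by Lemma~\ref{lem:surgery}(a), and its two disks have equal weight by Lemma~\ref{lem:disk}. Exchange them and repeat. Exchanges do not alter the weight enclosed in $F$ by a surviving circle. Eventually we reach $\ell$, or remove it as part of a light disk. Either way, $\ell$ is light.

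No component of $\partial F$ is light. Otherwise Lemma~\ref{lem:disk} would make the adjacent components of both $R_-$ and $R_+$ disks, and $C$ would be a trivial ball.

The light curves lie in finitely many maximal disks of $F$ bounded by light curves. By Reeb stability, $F$ enters a region just outside each maximal disk. Replace each maximal disk with its leaf disk pushed into this region, with inner leaf disks pushed further. Every circle in which one of these leaf disks meets $F$ is light, so the resulting surface $F'$ is embedded. It is homologous to $F$ rel boundary, and $E(F')\leq E(F)$. No curve of $F'\cap\Lambda$ bounds a light disk in its leaf. After discarding closed components if necessary, $F'$ is the frontier of a submanifold $A$ with $\Delta_C(A)=E(F')-E(R_-)$.

Choose a fibered neighbourhood of $\Lambda$ with horizontal boundary in $\Lambda$, doubling isolated leaves if necessary, and thin enough that $F'$ is vertical in it. Its complementary pieces $G_i$ are $E$-taut by Lemma~\ref{lem:guts}(a). A negative sphere in $R(A\cap G_i)$ would contain a light innermost disk, lying in $F'$ or in a leaf. By Lemma~\ref{lem:surgery}(a), in both cases its boundary would bound a light disk in a leaf. So there is no negative sphere, and \eqref{eq:sum} gives $\Delta_C(A)\geq0$.
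\end{proof}

\subsection{Finiteness}

\begin{lem}\label{lem:finite}
\leavevmode
\begin{enumerate}
\item For $t\leq T$, the number of cells in the guts of an $E$-taut lamination in any chamber is bounded in terms of $T$. This remains true if the inequalities defining $E$-tautness hold only up to an error $\varepsilon<\min w_e$.
\item For $E$-taut laminations in $M$, the bound is independent of $t$. For large $t$, all their product disks are light.
\end{enumerate}
\end{lem}

In each case it follows that only finitely many patterns and guts occur in a given chamber.

\begin{proof}
(a) Let $Y$ be a component of the union of the folded cells. It is an $I$-bundle over a surface $\Sigma$, and we may suppose that its horizontal boundary $\partial_hY$ lies in the bottom of a region. Its vertical boundary consists of rectangles on special cells. The total number of such rectangles is bounded by a constant $N$. Shrink $Y$ slightly so that its vertical boundary misses $L$. Then
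\[
\Delta(Y)=2t\chi(\Sigma)-w(\partial_hY).
\]
Since there are no sphere leaves, this rules out closed $\Sigma$. So there are at most $N$ components $Y$. The surface $R(Y)$ has at most $N$ spheres, and discarding one raises the energy by at most $2t$. Hence $w(\partial_hY)\leq2t(N+1)+\varepsilon$.

Each folded cell either contributes to such a weight or shares an arc of $L$ with a special cell. This bounds the size of the blocks. Light product disks then have bounded boundary length and bounded weight, so they have bounded size too.

(b) The boundary curves of the surfaces $\partial_hY$, framed by their leaves, lie in finitely many framed isotopy classes in $M\setminus L$, independently of $t$. For each class that bounds an embedded disk with this framing, choose one. Let $K$ bound their weights, and suppose $t>K$. By Lemma~\ref{lem:disk}, if one boundary circle of a vertical annulus of $Y$ bounds a disk in its leaf, then both circles bound leaf disks of weight at most $K$.

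If one of these disks contains a component of $\partial_hY$, then $w(\partial_hY)\leq2K$. Otherwise each such annulus and its two disks bound a ball in the region. Add these balls to $Y$ to get a topological $I$-bundle $Y'$. Its base is not closed, by Lemma~\ref{lem:closed}. No boundary circle of $\partial_hY'$ bounds a leaf disk. Therefore the base has $\chi\leq0$ and $R(Y')$ has no spheres, which forces $w(\partial_hY')=0$.

So the blocks are uniformly bounded. Their sutures then lie in finitely many framed isotopy classes, and the same use of Lemma~\ref{lem:disk} bounds the weights of all product disks when $t$ is large.
\end{proof}

\subsection{Limits and perturbations}

In this subsection $X$ is either $M$ or a chamber which misses the vertex.

Let $\Lambda$ be a lamination in $X$. Let $P$ be a pattern obtained from that of $\Lambda$ by inserting disks, so that each block of $P$ lies in a region of $\Lambda$. Let $y_n$ be levels for $P$ with respect to actions $\alpha_n$, and put $\Lambda_n=\Lambda(P,y_n)$. We say that $\Lambda_n$ \emph{converges} to $\Lambda$ if the following holds in the universal cover.
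\begin{itemize}
\item[$(*)$] If a positive transversal crossing $\Lambda$ leads from the region containing a block $b$ to the region containing a block $b'$, then $y_n(b)<y_n(b')$ for all large $n$.
\end{itemize}
Let $C$ be a compact union of cells of regions of $\Lambda$ which contains the blocks of $P$. Restricting $P$ and $y_n$ to the components of $C$ gives a lamination $\Lambda_n^C$ in $C$. It has the same blocks as $\Lambda_n$, but its outermost stacks run out to the levels $\pm\infty$.

\begin{lem}\label{lem:local}
Suppose $\Lambda_n$ converges to $\Lambda$. If $C$ is large enough, then $\Lambda_n$ and $\Lambda_n^C$ have the same guts for all large $n$.
\end{lem}

\begin{proof}
A product disk attached to a lifted block $b$ is found by following the gap at level $y_n(b)$ from cell to cell. Each step is determined by comparing $y_n(b)$ with the levels of the blocks in the next tetrahedron. A light product disk has at most $r$ cells, for some $r$ depending only on $P$ and $t$.

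Let $C$ contain all cells of regions of $\Lambda$ within $r+1$ steps of a block of $P$. During the first $r$ steps, comparisons with blocks in other regions of $\Lambda$ are decided by $(*)$, and they keep the gap inside $C$. Comparisons with blocks in the same region have the same outcome for $\Lambda_n$ and $\Lambda^C_n$. So the two laminations have the same light product disks.
\end{proof}

\begin{lem}[Limits]\label{lem:limit}
Let $\Lambda(P,y_n)$ be states for actions $\alpha_n$, and suppose $\alpha_n\to\alpha$ and $y_n\to y$. If $X=M$, assume that $\alpha$ has no global fixed point. Delete the stacks across which $y$ does not increase. Then the remaining pattern, with the levels $y$, defines a state $\Lambda$ for $\alpha$.
\end{lem}

\begin{proof}
The lamination $\Lambda$ is nonempty and carried by $B(P)$. By Lemma~\ref{lem:closed} it has no sphere leaves, its regions are irreducible, and it has no closed leaves if $X=M$. The states $\Lambda_n=\Lambda(P,y_n)$ converge to it.

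Take $C$ as in Lemma~\ref{lem:local}, large enough to contain the guts of $\Lambda$, and with a block of $P$ in each component. Each component is balanced and contains a mark, so by Remark~\ref{rmk:ball} it is not a trivial ball. For large $n$, the lamination $\Lambda_n^C$ is $E$-taut by Lemmas~\ref{lem:local} and~\ref{lem:guts}. By Proposition~\ref{prop:merge}, the components of $C$ are $E$-taut. Now Lemma~\ref{lem:guts}(a) shows that the guts of $\Lambda$ are $E$-taut, and Lemma~\ref{lem:guts}(b) shows that $\Lambda$ is.
\end{proof}

\begin{lem}[Perturbations]\label{lem:insert}
Let $\Lambda$ be $E$-taut, and suppose that $P$ is obtained by inserting disks only in guts which miss the vertex. Suppose that $\Lambda_n$ converges to $\Lambda$, and that $\Lambda_n^G$ is $E$-taut for each gut $G$ of $\Lambda$. Then $\Lambda_n$ is a state for all large $n$.
\end{lem}

\begin{proof}
Take $C$ as in Lemma~\ref{lem:local}, containing the guts of $\Lambda$. A light product disk of $\Lambda_n^C$ meets the annuli of these guts in cores. An innermost core would contradict the last assertion of Lemma~\ref{lem:guts}(b). So the product disk lies inside a gut of $\Lambda$. Hence for large $n$ the guts of $\Lambda_n$ are exactly the guts of the laminations $\Lambda_n^G$, and these are $E$-taut. Apply Lemma~\ref{lem:closed}, Remark~\ref{rmk:ball} and Lemma~\ref{lem:guts}(b).
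\end{proof}

\subsection{Decomposing a gut}

We first treat actions by translations, following Gabai's construction of taut decompositions \cite{Gabai}.

\begin{lem}\label{lem:abelian}
Let $t>0$, and let $X$ be an $E$-taut chamber which misses the vertex. Every action of $\pi_1(X)$ by translations has a state.
\end{lem}

\begin{proof}
The action is given by a class $u\in H^1(X;\R)$. By Lemma~\ref{lem:parity}, a state in $X$ has at most one block, and we may translate its levels so that a given lift has level zero. By Lemmas~\ref{lem:finite} and~\ref{lem:limit} and scaling, it therefore suffices to treat integral $u$.

Choose a minimizer $S_0$ dual to $u$ whose boundary meets each annulus in coherently oriented vertical intervals. Let $S_N$ be the oriented sum of $S_0$ with $N$ parallel copies of each of $R_-$ and $R_+$. Let $S_\infty$ be the corresponding infinite sum, which spirals onto $R_\pm$. We tilt its boundary so that it crosses the vertical intervals positively. Let $\mathcal K$ be the set of surfaces without spheres which have the same boundary as $S_\infty$, agree with it near $R_\pm$, and are homologous to it. Energy is defined on $\mathcal K$ up to an additive constant.

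We claim that it is bounded below. It is enough to show that $E(S)\geq 2NE(R_-)-O(1)$ for a minimizer $S$ with the boundary and homology class of $S_N$. Apply Lemma~\ref{lem:surgery}(b) to $S$ and $S_0$, and form the oriented sum of $S$ and $-S_0$. It has energy $E(S)+E(S_0)$ and contains no negative sphere. Its boundary consists of $2N$ cores of each annulus, and a bounded number of curves which run along $\partial S_0$ and cancel. Cap off the latter with disks and annuli of weight zero, and discard spheres. This raises the energy by $O(1)$ at most. The result is dual to an integer-valued function which is $0$ on $R_-$ and $2N$ on $R_+$. So it consists of $2N$ competitors and some closed surfaces, and the claim follows.

For $\varepsilon<\delta$, choose $S\in\mathcal K$ with energy within $\varepsilon$ of the infimum. By Remark~\ref{rmk:normal} we can take $S$ to be normal. No component of $S$ is a closed surface in a ball, so its closure is a lamination with irreducible regions. Counting intersections with $S$ gives it integer levels $y$ for $u$.

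Replacing the top or bottom of a region with a competitor produces another element of $\mathcal K$. So the regions are $E$-taut up to an error $\varepsilon$. By the proof of Lemma~\ref{lem:guts}(a), so are the guts. By Lemma~\ref{lem:finite}(a), the same pattern $P$ and the same guts occur for a sequence $\varepsilon\to0$, so these guts are $E$-taut. The lamination $\Lambda(P,y)$ is obtained by thickening the leaves of $S$, so it has the same guts. It is a state by Lemma~\ref{lem:guts}(b).
\end{proof}

Now let $V$ be the gut which misses the vertex in an $E$-taut lamination of $M$ with two blocks. Fix a mark $p$ in $V$ as a basepoint. The \emph{descendants} of $V$ are $V$ itself, the guts of states in $V$ for arbitrary actions, the guts of states in those, and so on. By Lemma~\ref{lem:parity}, a state in a descendant has exactly one block. This block has the same marks as $V$, and by additivity it has the same value of $k$.

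By Lemma~\ref{lem:finite}(a), each descendant $X$ has a bounded number of cells, and each of them lies in a cell of $V$. Therefore \emph{only finitely many subgroups of $\pi_1(V,p)$ arise as images of the groups $\pi_1(X,p)$.} This will allow us to argue by induction.

Given an action $\alpha$ of $\pi_1(X,p)$ and $v\in\R$, call $(\alpha,v)$ \emph{solvable} if $\alpha$ has a state in which the base lift of $p$ has level $v$. The fundamental group of the gut of such a state fixes $v$. If $\alpha$ itself fixes $v$, then $(\alpha,v)$ is solvable, using only the outermost stacks. We will use Lemma~\ref{lem:insert} in the following form.

\begin{itemize}
\item[$(\dagger)$] Suppose $(\alpha,v)$ is solved by a state with gut $X'$. Let $(\alpha_n,v_n)$ be a sequence such that $\alpha(g)v>v$ implies $\alpha_n(g)v_n>v_n$ for large $n$. If the restrictions of $(\alpha_n,v_n)$ to $X'$ are solvable, then $(\alpha_n,v_n)$ is solvable for large $n$.
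\end{itemize}
To see this, insert the patterns of the solutions into $X'$. Only finitely many patterns occur, so we may treat them one at a time. Extend the levels equivariantly. The hypothesis gives $(*)$, and in particular the levels increase across the old stacks for large $n$.

\begin{prop}\label{prop:jump}
Suppose $\rho(\pi_1(V,p))$ fixes $v$. Then there is a sequence $v_n>v$ converging to $v$ such that $(\rho|_{\pi_1(V)},v_n)$ is solvable.
\end{prop}

\begin{proof}[Proof under hypothesis (a)]
We first show that if $G\subset M$ is a compact connected submanifold whose group fixes a point, then $\pi_1(G)\to\pi_1(M)$ factors through a free group. Induct on the complexity of $\partial G$. A compression of $\partial G$ to the outside enlarges $G$ without changing the image of its group. A compression to the inside writes $\pi_1(G)$ as a free product of the groups of simpler pieces, possibly with a factor $\Z$. If there is no compression, then $\partial G$ consists of spheres by hypothesis (a). Then $G$ either lies in a ball or carries $\pi_1(M)$, and the second case is excluded because $\rho$ has no global fixed point.

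So choose a factorization $\pi_1(V)\to F\to\pi_1(M)$ with $F$ free. For a descendant $X$, let $H_X$ be the image of $\pi_1(X)$ in $F$. It is a finitely generated free group, and only finitely many such subgroups occur. We prove by induction on $H_X$, ordered by inclusion, that $(\alpha,v')$ is solvable in $X$ for \emph{every} action $\alpha$ of $H_X$ and every $v'\in\R$.

Let $\mathcal A$ be the space of actions of $H_X$ which do not fix $v'$. Recording the displacement of $v'$ under each element of a free basis identifies $\mathcal A$ with the product of $\R^r\setminus\{0\}$ and a contractible space. So every component of $\mathcal A$ contains an action by translations, which is solvable by Lemma~\ref{lem:abelian}. The solvable actions form a closed set by Lemmas~\ref{lem:finite} and~\ref{lem:limit}. If $\alpha\in\mathcal A$ is solved by a state with gut $X'$, then $H_{X'}$ fixes $v'$, so it is a proper subgroup of $H_X$. By induction and $(\dagger)$, the solvable actions also form an open set. Hence all of $\mathcal A$ is solvable.
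\end{proof}

\begin{proof}[Proof under hypothesis (b)]
We show by induction on the image of $\pi_1(X)$ in $\pi_1(V)$ that, for every descendant $X$, every sequence $v_n\downarrow v$ has a subsequence along which $(\rho|_{\pi_1(X)},v_n)$ is solvable. This is clear if $\pi_1(X)$ fixes infinitely many $v_n$.

Otherwise we use the argument of Thurston's stability theorem \cite{ThurstonStability}. Put $u(g)=\log\rho(g)'(v)$, unless this vanishes on all of $\pi_1(X)$. In that case let $d_n>0$ be the largest displacement of $v_n$ under a fixed finite generating set, pass to a subsequence, and put
\[
u(g)=\lim_{n\to\infty}\frac{\rho(g)v_n-v_n}{d_n}.
\]
In both cases $u$ is a nonzero homomorphism which factors through $\rho$, and $u(g)>0$ implies $\rho(g)v_n>v_n$ for large $n$. By Lemma~\ref{lem:abelian}, the action by translations through $u$ has a state. The group of its gut lies in $\ker u$, so it has smaller image in $\pi_1(V)$. Induction and $(\dagger)$ finish the proof.
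\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

In this section, a state is a state in $M$ for $\rho$ in which the base lift of the vertex has level $0$. Let $\mathcal T$ be the set of $t\geq0$ for which a state exists. We will show that $\mathcal T$ is unbounded.

\subsection{The initial state}

\begin{lem}\label{lem:start}
The set $\mathcal T$ is closed and contains $0$.
\end{lem}

\begin{proof}
Label the lifts of the vertex equivariantly by the orbit of $0$. In each lifted tetrahedron, place one stack between each pair of consecutive distinct labels. This gives a nonempty pattern with levels. It has no folded cells, and each central window contains a vertex of its face. So there is one block.

Each edge is a loop. It either lies in the block, or leaves the block once through $R_-$ and once through $R_+$. A competitor passing below the vertex must cross every arc of the first kind, and one passing above it must cross every arc of the second kind. So the block is $E$-taut for $t=0$. By Lemmas~\ref{lem:closed} and~\ref{lem:guts} we have a state.

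By Lemma~\ref{lem:guts}, whether a given state is also $E$-taut at another $t\leq T$ depends only on its blocks together with their product disks of weight less than $T$. There are finitely many possibilities for these by Lemma~\ref{lem:finite}(a), and each is $E$-taut for a closed set of $t$. So $\mathcal T\cap[0,T]$ is closed.
\end{proof}

\subsection{Comparing minimizers}

Let $t>0$. Suppose that all blocks of a state lie in one region, and let $C$ be a compact connected union of cells of that region which contains them. Then $C$ is $E$-taut and $k(C)=0$.

\begin{lem}\label{lem:nested}
Let $R_1$ and $R_2$ be minimizing competitors in $C$, with $R_1$ below $R_2$. If one of the three parts into which they cut $C$ has $k\neq0$, then exactly two do, and the third misses the vertex.
\end{lem}

\begin{proof}
Normalize $R_1$ and $R_2$, extend them over the product part of the region, and add them to the lamination. The blocks of the new lamination are $E$-taut, so there are at most two of them. The three values of $k$ sum to zero, so at least two are nonzero. Those two parts contain the blocks, and the third is a product.
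\end{proof}

\begin{lem}\label{lem:sign}
Let $R$ and $R'$ be minimizing competitors in $C$ which both pass below the vertex. If $k(R)$ and $k(R')$ are nonzero, then they are equal.
\end{lem}

\begin{proof}
An exchange on $R$ or $R'$ cannot sweep across the vertex. This follows by applying Lemma~\ref{lem:nested} to disjoint copies of the surface before and after the exchange. So by Lemma~\ref{lem:surgery}(b), we may assume that no circle of $R\cap R'$ bounds a light disk in either surface.

Let $A$ and $A'$ be the lower parts. The frontiers of $A\cup A'$ and $A\cap A'$ contain no negative spheres, and their energies add up to $2E(R_-)$. So all their spheres have energy zero, and discarding these leaves competitors of least energy. Let $R''$ be the minimizer obtained in this way from $A\cup A'$. It lies above both $R$ and $R'$.

We claim that the vertex lies above $R''$. If not, it lies in the ball bounded by a discarded sphere. This sphere has weight $2t$ and no light innermost disk. So it consists of two disks of weight $t$, each contained in $R$ or $R'$, and annuli of weight zero. A copy of the sphere pushed off $A\cup A'$ misses $R$ and $R'$, and so does the ball it bounds. Pushing one of the two disks across this ball is then an exchange which sweeps across the vertex. This is impossible.

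By Lemma~\ref{lem:nested}, the part of $C$ above $R''$ has $k\neq0$. So does the part below $R$. Hence the part between them has $k=0$, and $k(R)=k(R'')$. In the same way, $k(R')=k(R'')$.
\end{proof}

\subsection{Increasing the parameter}

\begin{prop}\label{prop:wall}
The set $\mathcal T$ is unbounded.
\end{prop}

\begin{proof}
Otherwise it has a largest element $t_0$, by Lemma~\ref{lem:start}. We work at $t=t_0$.

\medskip\noindent\emph{Step 1: splitting the block.}
Suppose that a state $\Lambda$ has one block. Let $C$ be this block with all its product disks attached. By additivity, $C$ is balanced for every $t$. It is $E$-taut at $t_0$. By Lemma~\ref{lem:guts} and the choice of $t_0$, it is not $E$-taut for any $t>t_0$.

A minimizing competitor $R$ at such a $t$ has $\chi(R)>\chi(R_-)$. As $t\downarrow t_0$, its Euler characteristic and weight range over a finite set. So for $t$ close to $t_0$, the surface $R$ is also minimizing at $t_0$, and $k(R)<0$. Make $R$ normal, extend it over the product part of the region, and add it to $\Lambda$. We obtain an $E$-taut lamination $\Lambda^+$ with two blocks. The lower one has $k<0$ and the upper one has $k>0$. We give both the level of the original block.

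If $\Lambda$ already has two blocks, put $\Lambda^+=\Lambda$. In either case $t_0>0$. Let $W$ be the gut of $\Lambda^+$ which contains the vertex, and let $V$ be the other gut. By Lemma~\ref{lem:parity}, the marks in $V$ do not depend on $\Lambda$. Fix a lift of one of them, and write $v(\Lambda)$ for its level.

\medskip\noindent\emph{Step 2: raising $V$.}
We claim that if $k(V)>0$, then there is a two-block state $\Lambda'$ with the same value of $k(V)$ and with $v(\Lambda')>v(\Lambda)$.

Proposition~\ref{prop:jump} gives states in $V$ with levels $v_n\downarrow v(\Lambda)$. We may assume they have the same pattern. Insert it into $V$, and leave the levels of $W$ unchanged. We check $(*)$ for $\Lambda^+$. If a transversal crosses $\Lambda$, then the limiting levels at its ends are strictly ordered. If it crosses only $R$, then it runs from a lift of $W$ to a lift of $V$ with the same limiting level, and the inequality holds because $v_n>v(\Lambda)$. The claim now follows from Lemma~\ref{lem:insert}.

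Conjugating $\rho$ by $x\mapsto-x$ reverses coorientations and changes the sign of $k$. So we may assume that $k(V)>0$ for some state. Then the set
\[
\mathcal S=\{v(\Lambda)\mid\Lambda\text{ is a two-block state with }k(V)>0\}
\]
is nonempty and has no largest element.

\medskip\noindent\emph{Step 3: the highest position.}
Every two-block state has a stack with $V$ below it and $W$ above it. Otherwise the stacks leading from $W$ to $V$ would form a closed surface, contrary to Lemma~\ref{lem:closed}. Such a stack bounds $v(\Lambda)$ from above in terms of the pattern, and there are finitely many patterns. So $v^*=\sup\mathcal S$ is finite.

Choose two-block states $\Lambda_n$ with a common pattern, with $k(V)=k_0>0$, and with $v(\Lambda_n)$ increasing strictly to $v^*$. By Lemma~\ref{lem:limit} they converge to a state $\Lambda$ with $v(\Lambda)=v^*$. We will show that $k(V)>0$ for $\Lambda^+$. Then Step~2 contradicts the definition of $v^*$.

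Take $C$ as in the proof of Lemma~\ref{lem:limit}, large enough to contain all product disks of $\Lambda$. If $C$ is disconnected, then $\Lambda$ has two blocks, and $k(V)=k_0$ by additivity.

Suppose $C$ is connected. Then $\pi_1(C)$ fixes $0$. In the lift of $C$ containing the base vertex, every lift of the vertex block of $\Lambda_n$ has level $0$. Every lift of the other block has negative level, because these levels increase strictly to $0$. Hence the disks of index $0^-$ in $\Lambda_n^C$ form a compact surface $R'$ which separates the two blocks. This surface is a competitor, and it passes below the vertex. By additivity it is minimizing, and $k(R')=k_0$.

If $\Lambda$ has two blocks, apply Lemma~\ref{lem:sign} to $R'$ and the competitor which runs over the top of $V$ and along the bottom of the rest of $C$. This gives $k(V)=k_0$. If $\Lambda$ has one block, then the surface $R$ from Step~1 has $k(R)<0$, so by Lemma~\ref{lem:sign} it cannot pass below the vertex. Therefore $V$ is the upper gut of $\Lambda^+$, and $k(V)>0$.
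\end{proof}

\subsection{Filling in the guts}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:wall} and Lemma~\ref{lem:finite}(b), there are states for a sequence $t_n\to\infty$ which have the same guts, and in which all product disks belong to the guts. Let $\Lambda$ be one of them. By Lemma~\ref{lem:guts}, it is $E$-taut for every large $t_n$. It has no closed leaves, by Lemma~\ref{lem:closed}.

Let $G$ be a component of the union of the guts and the compact components of the product part. Then $G$ is $E$-taut for arbitrarily large $t$. So $G$ is irreducible, $R_\pm$ are incompressible by Lemma~\ref{lem:surgery}(a), and $R_\pm$ minimize $-\chi$ among competitors. In other words, $G$ is a taut sutured manifold in the usual sense. Its sutures are nonempty because $\Lambda$ has no closed leaves.

By \cite[Theorem~4.2]{Gabai}, $G$ carries a cooriented foliation which is tangent to $R_\pm$ and meets each annulus in the suspension of a homeomorphism of the interval. This foliation is built from a hierarchy of connected surfaces with nonempty boundary, and has no closed leaf in the interior of $G$.

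The rest of the complement of $\Lambda$ consists of products $\Sigma\times I$, where $\Sigma$ is noncompact and $\partial\Sigma$ is compact. The boundary circles of such a surface are part of a free basis of $\pi_1(\Sigma)$. So any prescribed suspensions over $\partial\Sigma$ extend to a foliation of $\Sigma\times I$ transverse to the intervals. Together with $\Lambda$ and the foliations of the manifolds $G$, these form a cooriented foliation of $M$ without closed leaves. This foliation is taut, contrary to our standing assumption.
\end{proof}

\section{Questions}

\begin{ques}
Does Proposition~\ref{prop:jump} hold for every action $\rho$?
\end{ques}

A positive answer would remove the non-Haken hypothesis from Theorem~\ref{thm:A}. The remaining case is that of a closed incompressible surface whose group has a fixed point, near which the action is not $C^1$.

\begin{ques}
In Corollary~\ref{cor:pA}, when can the foliation be chosen transverse to the flow? Does the corollary hold for the hypertight stable Hamiltonian structures of \cite{Zung} in place of pseudo-Anosov flows?
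\end{ques}

\begin{ques}
For which actions $\rho$ is there a taut foliation whose lifted leaves are the components of the level sets of a $\rho$-equivariant submersion?
\end{ques}

\end{document}
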